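\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\vb}{\mathrm{vb}_1}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\bIrr}{\overline{\mathrm{Irr}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\begin{document}

\title[Betti numbers of groups that are not large]{Unbounded Betti numbers in finitely presented groups that are not large}
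\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is large if one of its finite index subgroups maps onto a non-abelian free group. The first Betti numbers of the finite index subgroups of a large group are unbounded, and it has been an open problem whether the converse holds for finitely presented groups. We construct a finitely presented counterexample. Its Betti numbers grow linearly along a chain of normal subgroups, and it can be taken to be torsion-free and hyperbolic.

We obtain these results by studying the families of irreducible unitary representations that come from virtually abelian quotients. For our group these families have unbounded dimension, but their members with infinite image have no first cohomology. The proof combines induction of representations with property (T) and expander codes.
\end{abstract}

\maketitle

\section{Introduction}

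For a finitely generated group $\Gamma$, write $b_1(\Gamma)=\dim H_1(\Gamma;\bbQ)$. The \emph{virtual first Betti number} $\vb(\Gamma)$ is the supremum of $b_1(H)$ over the finite index subgroups $H\leqs\Gamma$, and $\Gamma$ is \emph{large} if one of these subgroups maps onto a non-abelian free group. Large groups have $\vb=\infty$. The wreath product $\bbZ\wr\bbZ$ shows that the converse fails in general. However, this group is not finitely presented, and every finitely presented group mapping onto it is large (Howie~\cite{Howie}). Whether a \emph{finitely presented} group with $\vb=\infty$ must be large has remained open. The problem is recorded in the introduction to Bridson--Kochloukova~\cite{BK}; see also Button~\cite{Button} and Lackenby~\cite{Lackenby-detect}. In this article we show that the answer is no.

\begin{theorem}[Section \ref{vanishing}]\label{main}
There is a finitely presented group $G$ that is not large and has $\vb(G)=\infty$. In fact there is a surjection $G\to\SL_3(\bbZ)$ such that
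$$b_1(H)\geqs [G:H]$$
for every finite index subgroup $H$ containing its kernel.
\end{theorem}

\begin{corollary}[Section \ref{examples}]\label{hyp}
There is a torsion-free hyperbolic group with the same properties.
\end{corollary}

Earlier work gives many conditions under which abundant homology does force a finitely presented group to be large. Deficiency at least two suffices (Baumslag--Pride~\cite{BP}), as does an infinite cyclic cover with infinite dimensional first homology (Howie~\cite{Howie}). The results closest to ours are due to Lackenby. Suppose that the mod $p$ first Betti numbers grow linearly with the index along a chain of subgroups, each normal and of $p$--power index in the one before. If the chain is the derived $p$--series, then the group is large~\cite{Lackenby-detect}. For a general chain, either the group is large or it has property $(\tau)$ with respect to the chain~\cite{Lackenby-tau}. Applying Theorem~\ref{main} to the congruence subgroups of level $p^i$ shows that the second alternative cannot be removed, even if the \emph{rational} Betti numbers grow linearly.

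Finitely presented groups that are not large, but have unbounded mod $p$ Betti numbers, were already known. Ershov's Golod--Shafarevich groups with property (T) are examples~\cite{Ershov}, but they have $\vb=0$. For rational coefficients, Bridson and Kochloukova~\cite{BK} proved that $\vb$ is finite for finitely presented nilpotent-by-abelian-by-finite groups, and conjectured that it is finite for all finitely presented soluble groups. Our group contains $\SL_3(\bbZ)$, so it does not bear on that conjecture. We also leave the following question open.

\begin{question}
Is there a residually finite group as in Theorem~\ref{main}?
\end{question}

Our results are related to Ramras's work on the moduli space $\bIrr_n(\Gamma)$ of irreducible $n$--dimensional unitary representations~\cite{Ramras}. When $\Gamma$ has a finite index subgroup isomorphic to $\bbZ^k$, he separates the representations that are induced from a proper subgroup from those that give projective representations of a finite quotient, and deduces that $\bIrr_n(\Gamma)$ has dimension at most $k$. For crystallographic groups the bound is attained by representations induced from characters of the lattice. Applied to the virtually abelian quotients of an arbitrary group, this interprets $\vb$ as a measure of the size of the families $\{\Ind_H^\Gamma\chi\}$, where $\chi$ runs over the torus $\Hom(H,U(1))$. Largeness can be seen on the same families: if $H$ maps onto a non-abelian free group, then every character pulled back from that group has non-zero first cohomology. In our group the families are big but their cohomology vanishes. Our central result is the following.

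\begin{theorem}[Sections \ref{vanishing} and \ref{moduli}]\label{vanish-intro}
For the group $G$ of Theorem~\ref{main}, we have $H^1(H;\chi)=0$ whenever $H\leqs G$ has finite index and $\chi\colon H\to U(1)$ has infinite order. Consequently $H^1(G;\rho)=0$ for every irreducible $\rho\colon G\to U(n)$ whose image is infinite and virtually abelian.
\end{theorem}

It follows that, for infinitely many $n$, the space $\bIrr_n(G)$ contains an open set of dimension at least $n$ that consists entirely of representations induced from characters (Corollary~\ref{open-sets}).

From~\cite{Ramras} we take the argument of Section~\ref{moduli}; the dimension bound itself is not needed. The presentation of $G$ has a different origin. It is modelled on the graph codes of Tanner~\cite{Tanner} and Sipser--Spielman~\cite{SS}. Lackenby~\cite{Lackenby-tau} observed that a finitely presented group with linear growth of homology is either large or gives rise to good error-correcting codes, and our construction runs this observation backwards. Codes were related to expansion in semi-direct products by Alon, Lubotzky and Wigderson~\cite{ALW}. In Section~\ref{reps} we establish a spectral gap through an inequality $T^2\geqs cT$, a device familiar from \.Zuk~\cite{Zuk} and Ozawa~\cite{Ozawa}.

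\vspace{.1in}
\noindent{\bf Organization:} Section~\ref{background} collects what we need about cohomology, property (T) and codes. In Section~\ref{group} we define $G$ and estimate its Betti numbers. Section~\ref{reps} puts the cocycles of $G$ into a normal form, and Section~\ref{induction} studies the supports of such cocycles in induced representations. We prove the vanishing theorem for characters, and Theorem~\ref{main}, in Section~\ref{vanishing}. The consequences for moduli spaces are in Section~\ref{moduli}, and further examples are in Section~\ref{examples}.

\section{Background on cohomology, expansion and codes}\label{background}

This section recalls some standard facts, for which our references are Brown~\cite{Brown} and Bekka--de la Harpe--Valette~\cite{BHV}, and prepares the two finite objects from which $G$ is built. Throughout the article we fix the constants
$$\delta=\frac1{4000},\qquad \lambda=\frac{\delta^2}{10}.$$

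\subsection{Cocycles}

Let $V$ be a unitary representation of a group $\Gamma$. We write $gv$ for the action and $V^B$ for the space of vectors fixed by a subgroup $B$. We let $E_B$ denote the orthogonal projection onto $(V^B)^\perp$. A \emph{cocycle} is a map $b\colon\Gamma\to V$ with $b(gh)=b(g)+g\,b(h)$, and $H^1(\Gamma;V)$ is the space of cocycles modulo the coboundaries $g\mapsto gv-v$. Every cocycle satisfies
\begin{equation}\label{conj}
b(ghg^{-1})=g\,b(h)+(1-ghg^{-1})\,b(g).
\end{equation}

If $H\leqs\Gamma$ has finite index and $\sigma$ is a representation of $H$, then
$$\Ind_H^\Gamma\sigma=\bigoplus_{x\in\Gamma/H}V_x,$$
where $gV_x=V_{gx}$ and $H$ acts by $\sigma$ on the summand indexed by the trivial coset $x_0$. We write $v_x$ for the component of a vector $v$ in $V_x$.

\begin{theorem}[{\cite[Chapters III and VII]{Brown}}]\label{standard}
Let $H\leqs\Gamma$ have finite index.
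\begin{itemize}
\item Shapiro's Lemma: Sending a cocycle $b$ to $h\mapsto b(h)_{x_0}$ gives an isomorphism $H^1(\Gamma;\Ind_H^\Gamma\sigma)\to H^1(H;\sigma)$.
\item Restriction: For every complex representation $V$ of $\Gamma$, the restriction map $H^1(\Gamma;V)\to H^1(H;V)$ is injective.
\item Inflation: If $\Gamma\to\Delta$ is surjective and $V$ is a representation of $\Delta$, then $H^1(\Delta;V)\to H^1(\Gamma;V)$ is injective.
\end{itemize}
\end{theorem}

\begin{lemma}\label{abelian}
Let $V$ be a finite dimensional unitary representation of an abelian group $B$, and let $b\colon B\to V$ be a cocycle. There are a unique homomorphism $\tau\colon B\to V^B$ and a unique vector $w_B\perp V^B$ such that
$$b(a)=\tau(a)+aw_B-w_B\qquad(a\in B).$$
For a subgroup $C\leqs B$, the vector associated to $b|_C$ is $w_C=E_Cw_B$.
\end{lemma}

\begin{proof}
Decomposing $V$, we may assume that $B$ acts through a character $\theta$. If $\theta$ is trivial, then $b$ is a homomorphism. Otherwise choose $a_0$ with $\theta(a_0)\neq1$. Comparing $b(aa_0)$ with $b(a_0a)$ gives $b(a)=(\theta(a)-1)w_B$ for $w_B=b(a_0)/(\theta(a_0)-1)$, and no other vector has this property. The last statement follows from uniqueness, because $V^B\subset V^C$ and $(a-1)w_B=(a-1)E_Cw_B$ for $a\in C$.
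\end{proof}

\subsection{Property (T)}

From now on $\Lambda=\SL_3(\bbZ)$. This group is finitely presented (see Milnor~\cite[\S10]{Milnor}) and has finite quotients of unbounded order. It also has Kazhdan's property (T), which we use in the following form.

\begin{theorem}[{Kazhdan, Delorme; see \cite[Chapters 1 and 2]{BHV}}]\label{T}
There are a finite set $S\subset\Lambda$ and a constant $\kappa>0$ such that, in every unitary representation $V$ of $\Lambda$,
$$\max_{s\in S}\|sv-v\|\geqs\kappa\|v\|\quad\text{for all } v\perp V^\Lambda.$$
Moreover $H^1(\Lambda;V)=0$ for every such $V$.
\end{theorem}

We write $P$ for the orthogonal projection onto $V^\Lambda$.

\begin{lemma}\label{list}
There are a positive integer $d$ divisible by $4$, a fixed point free involution $j\mapsto j^*$ of $\{1,\ldots,d\}$, and elements $s_1,\ldots,s_d\in\Lambda$ (not necessarily distinct) with $s_{j^*}=s_j^{-1}$, such that the element $\mu=\frac1d\sum_js_j$ of the group algebra satisfies
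$$\|\mu-P\|\leqs\lambda$$
in every unitary representation of $\Lambda$.
\end{lemma}

\begin{proof}
The self-adjoint element
$$\nu=1-\frac1{4|S|}\sum_{s\in S}(1-s)^*(1-s)=\frac12+\frac1{4|S|}\sum_{s\in S}(s+s^{-1})$$
is the average of a list of $4|S|$ group elements. It acts as the identity on $V^\Lambda$. On $(V^\Lambda)^\perp$ we have $0\leqs\nu\leqs1-\kappa^2/(4|S|)$. So there is $k\geqs1$, independent of $V$, with $\|\nu^k-P\|\leqs\lambda$. Write $\nu^k$ as the average of a list of $(4|S|)^k$ group elements and append their inverses to the list. Since $\nu^k$ is self-adjoint, the average does not change.
\end{proof}

\subsection{Codes}

We need a linear code that has large distance over all coefficient groups at once. The usual random construction of low density parity checks (compare~\cite{SS}) provides one.

\begin{lemma}\label{code}
Let $d$ be a positive integer divisible by $4$. There is an abelian group $A$, presented as an abelian group by generators $u_1,\ldots,u_d$ and $d/4$ relations, with the following property. Every non-trivial homomorphism from $A$ to an abelian group is non-trivial on more than $\delta d$ of the generators $u_j$.
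\end{lemma}

\begin{proof}
Put $r=d/4$. For each $j$, make four independent uniform choices from $\{1,\ldots,r\}$, and let $n_{ij}$ be the number of times $i$ is chosen for $j$. Call a non-empty set $J\subset\{1,\ldots,d\}$ \emph{bad} if there is no $i$ with $\sum_{j\in J}n_{ij}=1$. If $J$ is bad and $|J|=k\leqs\delta d$, then the $4k$ choices made for $J$ lie in some set of size $2k$. The probability of this is at most
$$\binom r{2k}\Big(\frac{2k}r\Big)^{4k}\leqs\Big(\frac{2ek}r\Big)^{2k}=\Big(\frac{8ek}d\Big)^{2k}.$$
There are at most $(ed/k)^k$ sets of size $k$, and $64e^3\delta<1/3$. Hence the expected number of bad sets of size at most $\delta d$ is bounded by
$$\sum_{1\leqs k\leqs\delta d}\Big(\frac{64e^3k}d\Big)^k\leqs\sum_{k\geqs1}3^{-k}<1.$$
Fix an outcome with no such bad set, and define $A$ by the relations $\prod_ju_j^{n_{ij}}=1$ for $1\leqs i\leqs r$.

Let $\theta$ be a non-trivial homomorphism and let $J=\{j\mid\theta(u_j)\neq1\}$. If $|J|\leqs\delta d$, then some relation involves exactly one generator indexed by $J$, and it does so with exponent $1$. That generator is then killed by $\theta$, which is absurd.
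\end{proof}

\section{The group}\label{group}

Fix $d$ and $s_1,\ldots,s_d$ as in Lemma~\ref{list}, and then $A$ and $u_1,\ldots,u_d$ as in Lemma~\ref{code}.

\begin{definition}\label{def-G}
The group $G$ is the quotient of the free product $\Lambda*A$ by the relations
\begin{align}
u_j&=s_j\,u_{j^*}\,s_j^{-1} &&(1\leqs j\leqs d),\label{rel1}\\
[u_i,\;s_j\,u_k\,s_j^{-1}]&=1 &&(1\leqs i,j,k\leqs d).\label{rel2}
\end{align}
\end{definition}

Since $\Lambda$ and $A$ are finitely presented, so is $G$. Killing $A$ gives a retraction $G\to\Lambda$. For a subgroup $R\leqs\Lambda$, we write $G_R$ for its inverse image in $G$. We use the same letter for $A$ and for its image in $G$, and we set
$$A_j=s_jAs_j^{-1},\qquad B_j=\la A,A_j\ra.$$
The relations say that $u_j\in A\cap A_j$ and that $B_j$ is abelian.

\begin{proposition}\label{betti}
If $R\leqs\Lambda$ has finite index, then $b_1(G_R)\geqs\frac d4[G:G_R]$. If $R$ is also normal, then $G/G_R$ acts faithfully on $H_1(G_R;\bbQ)$.
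\end{proposition}

\begin{proof}
Let $M$ be the quotient of the left $\bbZ[\Lambda]$--module $\bbZ[\Lambda]\otimes_{\bbZ}A$ by the submodule generated by the elements $1\otimes u_j-s_j\otimes u_{j^*}$. The elements indexed by $j$ and $j^*$ generate the same submodule. So $M$ has a presentation with $d$ generators and $d/4+d/2=3d/4$ relations.

The identity of $\Lambda$ and the map $a\mapsto1\otimes a$ define a surjection $G\to M\rtimes\Lambda$: the relations (\ref{rel1}) hold by the definition of $M$, and the relations (\ref{rel2}) hold because $M$ is abelian. Therefore $G_R$ maps onto $M\rtimes R$, and hence onto the group of coinvariants $M_R$. With $n=[\Lambda:R]=[G:G_R]$, the abelian group $M_R$ has a presentation with $dn$ generators and $3dn/4$ relations. Its rank is thus at least $dn/4$.

If $R$ is normal, then $M_R\otimes\bbQ$ is the cokernel of a map of modules $\bbQ[\Lambda/R]^{3d/4}\to\bbQ[\Lambda/R]^d$. By semisimplicity it contains the regular representation. It is also an equivariant quotient of $H_1(G_R;\bbQ)$, which proves faithfulness.
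\end{proof}

\section{Representations and cocycles}\label{reps}

In this section $V$ is a unitary representation of $G$. We abbreviate $E=E_A$ and $F_j=E_{\la u_j\ra}$, and we note that $E_{A_j}=s_jEs_j^{-1}$.

\begin{lemma}\label{projections}
For each $j$, the projections $E$ and $E_{A_j}$ commute, $F_jE=F_j$, and $EE_{A_j}\geqs F_j$. Furthermore
$$\frac1d\sum_{j=1}^dF_j\geqs\delta E.$$
\end{lemma}

\begin{proof}
The subgroups $A$ and $A_j$ commute, so $E_{A_j}$ commutes with the action of $A$, and hence with $E$. Thus $EE_{A_j}$ is the projection onto $(V^A)^\perp\cap(V^{A_j})^\perp$. Since $u_j\in A\cap A_j$, this intersection contains the image of $F_j$. This proves the first sentence.

For the last inequality, apply the spectral theorem to $A$. Then $E$ is the spectral projection of the set of non-trivial characters, and $F_j$ is the spectral projection of the set of characters that are non-trivial on $u_j$. By Lemma~\ref{code}, each member of the first set belongs to more than $\delta d$ of the others.
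\end{proof}

\begin{proposition}\label{gap}
If $v\in V^\Lambda$ is orthogonal to $V^G$, then $\|Ev\|^2\geqs\frac\delta2\|v\|^2$.
\end{proposition}

\begin{proof}
Let $T$ be the restriction of $PE$ to $V^\Lambda$. This is a positive operator on $V^\Lambda$, with $\la Tv,v\ra=\|Ev\|^2$. Its kernel is $V^\Lambda\cap V^A=V^G$.

For any $v\in V^\Lambda$ we have $s_jEv=E_{A_j}v$. Lemma~\ref{projections} therefore gives
$$\la\mu Ev,Ev\ra=\frac1d\sum_j\la EE_{A_j}v,v\ra\geqs\delta\|Ev\|^2.$$
By Lemma~\ref{list}, the left side is at most $\|PEv\|^2+\lambda\|Ev\|^2$. As $\delta-\lambda\geqs\delta/2$, we obtain $T^2\geqs\frac\delta2T$. Hence the spectrum of $T$ misses the interval $(0,\delta/2)$, and $T\geqs\delta/2$ on the orthogonal complement of its kernel.
\end{proof}

The same estimate lets us remove the coboundary part of a cocycle on all of the groups $B_j$ simultaneously.

\begin{definition}
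A cocycle $b\colon G\to V$ is \emph{normalized} if it vanishes on $\Lambda$ and, for every $j$, restricts to a homomorphism $B_j\to V^{B_j}$.
\end{definition}

\begin{proposition}\label{normal-form}
If $V$ is finite dimensional, then every class in $H^1(G;V)$ contains a normalized cocycle.
\end{proposition}

\begin{proof}
By Theorem~\ref{T}, the class contains a cocycle $b$ vanishing on $\Lambda$. Let $w=w_A$ be the vector given by Lemma~\ref{abelian}. Adding the coboundary of a vector $v\in V^\Lambda$ keeps $b$ zero on $\Lambda$ and replaces $w$ by $w+Ev$. So we may assume that $w\perp E(V^\Lambda)$. Since $Ew=w$, this means that $Pw=0$.

Write $w_j=w_{B_j}$. By (\ref{conj}) we have $b(s_jas_j^{-1})=s_jb(a)$ for $a\in A$, and so $w_{A_j}=s_jw$. The last statement of Lemma~\ref{abelian} now shows that
\begin{equation}\label{wj}
w=Ew_j,\qquad s_jw=E_{A_j}w_j.
\end{equation}
Using Lemma~\ref{projections}, we find
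$$\la s_jw,w\ra=\la EE_{A_j}w_j,w_j\ra\geqs\|F_jw_j\|^2=\|F_jEw_j\|^2=\la F_jw,w\ra.$$
Averaging over $j$ gives $\la\mu w,w\ra\geqs\delta\|w\|^2$. On the other hand, $Pw=0$ implies $\la\mu w,w\ra\leqs\lambda\|w\|^2$. Since $\lambda<\delta$, we conclude that $w=0$.

By (\ref{wj}), the vector $w_j$ is then fixed by both $A$ and $A_j$. It is also orthogonal to $V^{B_j}$, so it is zero. This says that $b$ is normalized.
\end{proof}

\section{Induction}\label{induction}

In this section $H\leqs G$ is a subgroup of finite index and $X=G/H$. We consider the representations $\Ind_H^G\chi=\bigoplus_{x\in X}V_x$ induced from characters $\chi\colon H\to U(1)$. All of them are indexed by the same set $X$, and this allows us to compare cocycles with values in different representations.

The \emph{support} of a vector $v$ is $\supp(v)=\{x\in X\mid v_x\neq0\}$. Note that $\supp(gv)=g\,\supp(v)$. For a normalized cocycle $b$, put
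$$Y(b)=\bigcup_{a\in A}\supp\,b(a).$$

\begin{definition}
A subset $Y\subset X$ is \emph{admissible} if it is non-empty and
\begin{enumerate}
\item each of the sets $s_jY$ is $A$--invariant;
\item each $y\in Y$ lies in $s_jY$ for at least $\delta d$ values of $j$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{support}
Let $b\colon G\to\Ind_H^G\chi$ be a non-zero normalized cocycle. Then $Y(b)$ is admissible, and each $s_jY(b)$ is a union of supports of $A$--fixed vectors.
\end{lemma}

\begin{proof}
Since $G$ is generated by $\Lambda$ and $A$, the restriction $b|_A$ is non-zero. So $Y(b)$ is non-empty. For $a\in A$, the vector $b(a)$ is fixed by $B_{j^*}$, which contains $s_j^{-1}As_j$. Therefore $s_jb(a)$ is fixed by $A$. This gives the last statement, and with it condition (1).

Let $y\in Y(b)$. Then $a\mapsto b(a)_y$ is a non-trivial homomorphism $A\to V_y$. By Lemma~\ref{code}, we have $b(u_j)_y\neq0$ for more than $\delta d$ values of $j$. Equations (\ref{conj}) and (\ref{rel1}) give $b(u_j)=s_jb(u_{j^*})$, so $y\in s_jY(b)$ for each of these values.
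\end{proof}

The next result shows that two admissible sets can never be far apart, however large $X$ is.

\begin{proposition}\label{meet}
If $Y,Y'\subset X$ are admissible, then $s_jY\cap Y'\neq\emptyset$ for some $j$.
\end{proposition}

\begin{proof}
We work in the permutation representation $L^2(X)$, taken with respect to the uniform probability measure. Its $G$--fixed vectors are the constants. Let $f$ be the indicator function of $Y$ and let $\alpha=|Y|/|X|$, so that $\|f\|=\sqrt\alpha$. Write $Pf=\alpha+v$, where $v$ is $\Lambda$--fixed and orthogonal to the constants.

By condition (1), the function $\mu f$ is $A$--fixed. Hence
$$\|Ev\|=\|E(Pf-\mu f)\|\leqs\lambda\sqrt\alpha,$$
and Proposition~\ref{gap} gives $\|v\|\leqs\lambda\sqrt{2\alpha/\delta}$. It follows that
\begin{equation}\label{mixing}
\|\mu f-\alpha\|\leqs\|\mu f-Pf\|+\|v\|\leqs\lambda\big(1+\sqrt{2/\delta}\,\big)\sqrt\alpha\leqs\frac\delta3\sqrt\alpha.
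\end{equation}
Condition (2) says that $\mu f\geqs\delta$ on $Y$. Combining this with (\ref{mixing}), we get
$$\delta\alpha\leqs\la\mu f,f\ra\leqs\alpha^2+\frac\delta3\alpha,$$
so $\alpha\geqs2\delta/3$. In the same way $\alpha'=|Y'|/|X|\geqs2\delta/3$. If $f'$ is the indicator function of $Y'$, then (\ref{mixing}) yields
$$\frac1d\sum_j\frac{|s_jY\cap Y'|}{|X|}=\la\mu f,f'\ra\geqs\sqrt{\alpha\alpha'}\Big(\sqrt{\alpha\alpha'}-\frac\delta3\Big)>0.\qedhere$$
\end{proof}

\section{The vanishing theorem}\label{vanishing}

A character of infinite order determines a real cohomology class, and hence an admissible set. We will see that this set leaves no room for the support of a cocycle twisted by the character.

\begin{theorem}\label{vanish}
Let $H\leqs G$ have finite index, and let $\chi\colon H\to U(1)$ be a character of infinite order. Then $H^1(H;\chi)=0$.
\end{theorem}

\begin{proof}
Put $X=G/H$ and $V=\Ind_H^G\chi$. The group $\chi(H)$ is infinite, abelian and finitely generated. So there is a non-zero homomorphism $c\colon H\to\bbR$ that vanishes on $\ker\chi$. By Shapiro's Lemma and Proposition~\ref{normal-form}, there is a normalized cocycle $b'\colon G\to\Ind_H^G1$ with
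$$b'(h)_{x_0}=c(h)\qquad(h\in H).$$
Here we identify $\Ind_H^G1$ with the space of functions on $X$. The set $Y'=Y(b')$ is admissible by Lemma~\ref{support}.

We claim that every $A$--fixed vector of $V$ vanishes on $Y'$. Let $y=gH\in Y'$, and choose $a\in A$ with $b'(a)_y\neq0$. Since $b'|_A$ is a homomorphism, we may replace $a$ by a positive power and so assume that $ay=y$. Then $h=g^{-1}ag$ lies in $H$. Evaluating (\ref{conj}) at $y$ gives
$$c(h)=b'(h)_{x_0}=b'(a)_y\neq0.$$
Hence $\chi(h)\neq1$. But $a$ acts on the line $V_y$ as multiplication by $\chi(h)$, so a vector fixed by $a$ has no component in $V_y$. This proves the claim.

Now suppose that $H^1(H;\chi)\neq0$. Shapiro's Lemma and Proposition~\ref{normal-form} provide a non-zero normalized cocycle $b\colon G\to V$. By Lemma~\ref{support}, the set $Y=Y(b)$ is admissible, and each $s_jY$ is a union of supports of $A$--fixed vectors of $V$. The claim shows that $s_jY\cap Y'=\emptyset$ for all $j$, contradicting Proposition~\ref{meet}.
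\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
The finite index subgroups of $G$ that contain the kernel of $G\to\Lambda$ are the groups $G_R$ with $R$ of finite index in $\Lambda$. Since $d\geqs4$, Proposition~\ref{betti} gives $b_1(G_R)\geqs[G:G_R]$. These indices are unbounded, so $\vb(G)=\infty$.

Suppose that $G$ is large, so that a finite index subgroup $H$ maps onto the free group $F$ of rank two. Choose a character $\chi\colon F\to U(1)$ of infinite order. The cocycles of $F$ with coefficients in $\chi$ form a space of dimension two, and the coboundaries form a space of dimension one. So $H^1(F;\chi)\neq0$. By inflation, the pullback of $\chi$ to $H$ is a character of infinite order with non-zero first cohomology. This contradicts Theorem~\ref{vanish}. \hfill$\Box$

\section{The moduli space of irreducible representations}\label{moduli}

We now describe $\bIrr_n(G)$ near the representations with virtually abelian image, following the division into induced and projective representations in~\cite[\S5]{Ramras}. We use the following form of this division, which is a case of Clifford's theorem.

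\begin{lemma}\label{clifford}
Let $\rho$ be an irreducible unitary representation of a group $\Gamma$ on a finite dimensional space $V$, with virtually abelian image. There are finite index subgroups $K\leqs H\leqs\Gamma$, with $K$ normal in $\Gamma$, and a decomposition
$$V=\Ind_H^\Gamma\sigma=\bigoplus_{x\in\Gamma/H}V_x$$
in which $K$ acts on each $V_x$ through a character $\chi_x$. For $x\neq y$, the character $\chi_x\chi_y^{-1}$ has infinite order. If $\rho$ has infinite image, then each $\chi_x$ has infinite order.
\end{lemma}

In particular, $\sigma$ defines a projective representation of the finite group $H/K$.

\begin{proof}
The identity component of the closure of $\rho(\Gamma)$ is a torus $D$, which is open and normal in that closure. So $K=\rho^{-1}(D)$ is normal of finite index, and $\rho(K)$ is dense in $D$. Let the $V_x$ be the weight spaces of $D$. By irreducibility, $\Gamma$ permutes them transitively. Let $H$ be the stabilizer of one of them, and let $\sigma$ be the representation of $H$ on that weight space.

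A non-trivial character of a torus has infinite order on every dense subgroup, which gives the statement about $\chi_x\chi_y^{-1}$. If $\rho(\Gamma)$ is infinite, then $D$ is non-trivial. Hence one weight is non-trivial, and by transitivity all of them are.
\end{proof}

Part (1) of the next result completes the proof of Theorem~\ref{vanish-intro}.

\begin{theorem}\label{local}
Let $\rho\colon G\to U(n)$ be irreducible with virtually abelian image, and write $\rho=\Ind_H^G\sigma$ as in Lemma~\ref{clifford}.
\begin{enumerate}
\item If $\rho$ has infinite image, then $H^1(G;\rho)=0$.
\item There is an isomorphism $H^1(G;\End\,\rho)\cong H^1(H;\End\,\sigma)$.
\item If $\sigma$ is one-dimensional, then induction maps a neighborhood of $\sigma$ in $\Hom(H,U(1))$ homeomorphically onto a neighborhood of $[\rho]$ in $\bIrr_n(G)$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $K$ acts on a representation $W$ of $G$ by a sum of unitary characters of infinite order, then $H^1(K;W)=0$ by Theorem~\ref{vanish}. Since restriction is injective, $H^1(G;W)=0$ as well. Taking $W=\rho$ proves (1). For (2), we have a decomposition of representations of $G$,
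$$\End\,\rho=\Ind_H^G(\End\,\sigma)\oplus\bigoplus_{x\neq y}\Hom(V_x,V_y).$$
The sum over $x\neq y$ has no first cohomology by the same observation, and Shapiro's Lemma applies to the first term.

For (3), choose coset representatives for $G/H$, so that induction becomes a continuous map $\Hom(H,U(1))\to\Hom(G,U(n))$. Restriction of characters from $H$ to $K$ has finite kernel, and $H$ is the stabilizer of $\sigma|_K$ in $G$. So every small enough open neighborhood $O$ of $\sigma$ has two properties. First, restriction to $K$ is injective on $O$. Second, if $\chi,\chi'\in O$ and $g\notin H$, then $g$ does not conjugate $\chi|_K$ to $\chi'|_K$. Restricting to $K$, we see that the representations $\Ind_H^G\chi$ with $\chi\in O$ are irreducible and pairwise non-isomorphic. By Schur's Lemma, the continuous map
$$\Phi\colon O\times\PU(n)\longrightarrow\Hom(G,U(n)),\qquad(\chi,u)\mapsto u\,(\Ind_H^G\chi)\,u^{-1},$$
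is injective. Its domain is a manifold of dimension $b_1(H)+n^2-1$.

A finite presentation of $G$ describes $\Hom(G,U(n))$ as a fiber of a smooth map between powers of $U(n)$. The kernel of the differential of this map at $\rho$ is the space of cocycles with values in the Lie algebra $\mathfrak u(n)$ (Weil~\cite{Weil}). The coboundaries have dimension $n^2-1$. The complexification of $\mathfrak u(n)$ is $\End\,\rho$, so by (2) the cohomology has real dimension $b_1(H)$. By the implicit function theorem, a neighborhood of $\rho$ in $\Hom(G,U(n))$ therefore lies in a manifold of dimension $b_1(H)+n^2-1$.

Invariance of domain now shows that the image of $\Phi$ is a neighborhood of $\rho$. Thus induction embeds a compact neighborhood of $\sigma$ in the Hausdorff space $\bIrr_n(G)$. Since $O$ may be taken arbitrarily small and the quotient map to the moduli space is open, the image of this embedding is a neighborhood of $[\rho]$.
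\end{proof}

\begin{corollary}\label{open-sets}
Let $R$ be a normal subgroup of index $n$ in $\Lambda$. Then $\bIrr_n(G)$ has a non-empty open subset that is a manifold of dimension $b_1(G_R)\geqs n$ and consists of representations induced from characters of $G_R$.
\end{corollary}

\begin{proof}
Put $H=G_R$. By Proposition~\ref{betti}, the linear map $c\mapsto gc-c$ on $H^1(H;\bbR)$ is non-zero for each $g\notin H$. So for almost every $c$, none of the homomorphisms $gc-c$ with $g\notin H$ takes all its values in $2\pi\bbQ$. For such a $c$, the $n$ conjugates of $\chi=e^{ic}$ remain distinct on every finite index subgroup of $H$. Hence $\Ind_H^G\chi$ is irreducible, and the weight spaces in the proof of Lemma~\ref{clifford} are its $n$ coordinate lines. Now apply Theorem~\ref{local}(3).
\end{proof}

\section{Examples}\label{examples}

We finish by deriving two further groups from $G$. The first uses the following version of the Rips construction.

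\begin{theorem}[Ollivier--Wise~\cite{OW}, Belegradek--Osin~\cite{BO}]\label{rips}
Every finitely presented group is the quotient of a torsion-free hyperbolic group by a normal subgroup with property (T).
\end{theorem}

\noindent{\bf Proof of Corollary~\ref{hyp}.}
Write $G=\Gamma/N$ as in Theorem~\ref{rips}. The inverse image in $\Gamma$ of $G_R$ has the same index and maps onto $G_R$, so it satisfies the same lower bound on $b_1$.

Suppose that a finite index subgroup $H\leqs\Gamma$ maps onto a non-abelian free group. Property (T) passes to finite index subgroups and to quotients, so the image of $H\cap N$ is a free group with property (T). It is therefore trivial. The surjection then factors through $H/(H\cap N)$, which has finite index in $G$. This contradicts Theorem~\ref{main}. \hfill$\Box$

\vspace{.1in}
The second example shows that, with mod $p$ coefficients, linear growth of homology along a chain is compatible with property (T) itself.

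\begin{proposition}
Let $p$ be a prime, and let $G(p)$ be the quotient of $G$ by the relations $u_j^p=1$ for $1\leqs j\leqs d$. Then $G(p)$ is finitely presented and has property (T). If $R\leqs\Lambda$ has finite index, then its inverse image $H\leqs G(p)$ satisfies
$$\dim H_1(H;\bbF_p)\geqs[G(p):H].$$
\end{proposition}

\begin{proof}
The group $G(p)$ maps onto $(M/pM)\rtimes\Lambda$, and the count in Proposition~\ref{betti} is valid over $\bbF_p$. This gives the inequality.

Let $V$ be a unitary representation of $G(p)$ with a sequence of almost invariant unit vectors $v_i$. Theorem~\ref{T} gives $\|v_i-Pv_i\|\to0$. The image of $A$ in $G(p)$ is finite and $1-E$ is the average over it, so $\|Ev_i\|\to0$. Hence $\|Pv_i\|\to1$ and $\|EPv_i\|\to0$. By Proposition~\ref{gap}, this is impossible if $V^G=0$.
\end{proof}

\begin{remark}
Property (T) and the commutation relations (\ref{rel2}) would not suffice without the code. Consider the group generated by $\Lambda$ and one further element $a$, subject to $[a,s_jas_j^{-1}]=1$ for all $j$. If $R$ is a normal subgroup of $\Lambda$ of finite index greater than $d+1$, then the inverse image of $R$ maps onto the right-angled Artin group on the Cayley graph of $\Lambda/R$ with respect to the $s_j$. This graph has two non-adjacent vertices, so the group is large. In $G$, Lemma~\ref{code} and the relations (\ref{rel1}) force every non-zero normalized cocycle in Section~\ref{induction} to be supported on a definite proportion of $X$, and this is what rules out such a pair.
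\end{remark}

\end{document}
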